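\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,mathrsfs,stmaryrd,enumitem}
\usepackage[textwidth=16cm,centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{step}{Step}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\Sg}{\mathbf{S}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\eps}{\varepsilon}
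\newcommand{\lb}{\llbracket}
\newcommand{\rb}{\rrbracket}

\title{Min-max energies of manifold-valued maps\\ and widths of their singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider families of maps from a closed oriented manifold of dimension $n>k\geq2$ into a closed manifold~$\NN$ whose fundamental group acts trivially on~$\pi_{k-1}(\NN)$. We determine the leading term of the min-max values of the $p$-Dirichlet energy as $p\uparrow k$, and of the Ginzburg--Landau energy as $\eps\to0$. In both cases the coefficient is a width, in the sense of Almgren, of cycles of codimension~$k$ with coefficients in~$\pi_{k-1}(\NN)$. In particular, the two-parameter min-max value of the complex Ginzburg--Landau functional, divided by~$\pi|\log\eps|$, converges to the codimension-two width. We also prove that the mountain pass energy between two maps that are not $(k-1)$-homotopic grows at least like~$1/(k-p)$, for every closed target.
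\end{abstract}

\section{Introduction}

\paragraph{Motivation and background.}
Let $\MM\subseteq\R^\nu$ and $\NN\subseteq\R^{\nu'}$ be smooth, closed, connected submanifolds, let $n:=\dim\MM$, and let $k$ be an integer with $2\leq k\leq n$. Two smooth maps $u,v\colon\MM\to\NN$ are called $j$-homotopic if their restrictions to the $j$-skeleton of a triangulation are homotopic. Suppose that they are $(k-2)$-homotopic but not $(k-1)$-homotopic. By the work of Hang and Lin~\cite{HangLin}, they can be joined by a path in $W^{1,p}(\MM,\NN)$ when $p<k$, but not when $p=k$. The energy barrier between them is
\[
 \gamma_p(u,v):=\inf\Big\{\max_{0\leq t\leq1}\int_\MM|\nabla u_t|^p\colon
 (u_t)\textrm{ is a path from } u \textrm{ to } v \textrm{ in } W^{1,p}(\MM,\NN)\Big\}.
\]
Stern~\cite{Stern-MP} proved that $\gamma_p(u,v)\leq C/(k-p)$. When the manifolds are oriented and $u$, $v$ induce different maps on real cohomology in degree~$k-1$, he showed that this rate is optimal, and he bounded $\liminf_{p\to k}(k-p)\gamma_p(u,v)$ from below in terms of a min-max mass of integral cycles of codimension~$k$. Two problems remain. The first is to find the rate when differential forms do not distinguish $u$ from~$v$, as happens for the Hopf map and for torsion classes. The second is to decide whether $(k-p)\gamma_p(u,v)$ converges, and to what.

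The second problem has a counterpart in Ginzburg--Landau theory. Stern~\cite{Stern-GL} (see also Cheng~\cite{Cheng}) studied the critical values
\begin{equation}\label{cGL}
 c_\eps(\MM):=\inf_F\,\sup_{a\in\overline B^2}\int_\MM
 \Big(\frac12|\nabla F_a|^2+\frac{(1-|F_a|^2)^2}{4\eps^2}\Big),
\end{equation}
where $F\colon\overline B^2\to W^{1,2}(\MM,\R^2)$ is continuous and $F_a\equiv a$ for $|a|=1$. These values are of order~$|\log\eps|$, and the construction was proposed as an alternative to the min-max theory of Almgren and Pitts~\cite{Almgren,Pitts} in codimension two. One would like to know whether the two theories produce the same number.

In codimension one, for the Allen--Cahn functional, one inequality is due to Guaraco~\cite{Guaraco} and the other to Dey~\cite{Dey}. In higher codimension, min-max energies have been bounded from below by widths; see~\cite{Stern-MP,Stern-PhD} and, for the Abelian Yang--Mills--Higgs functional,~\cite{PPS}. As far as we know, a matching upper bound has not been proved, even for~$\NN=\Sp^1$. The $\Gamma$-limits of the functionals are known for $(k-2)$-connected targets with Abelian fundamental group~\cite{ABO,CO2,CLOBO,CFP}. However, $\Gamma$-convergence produces recovery maps one at a time, and it does not control the energy of a continuous family passing through them.

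\paragraph{Content of this paper.}
We treat these problems together. Let $1\leq m\leq k$ and let $f\colon\MM\times\Sp^{m-1}\to\NN$ be smooth. We set
\[
 \gamma_p(f):=\inf_F\sup_{a\in\overline B^m}\int_\MM|\nabla F_a|^p,
 \qquad
 c_\eps(f):=\inf_F\sup_{a\in\overline B^m}\int_\MM\big(|\nabla F_a|^k+\eps^{-k}W(F_a)\big).
\]
In both cases $F$ is a continuous map on~$\overline B^m$ with $F_a=f(\cdot,a)$ for $|a|=1$. It takes values in $W^{1,p}(\MM,\NN)$ in the first case and in $W^{1,k}(\MM,\R^{\nu'})$ in the second. The potential $W\geq0$ is continuous, with $W^{-1}(0)=\NN$ and $\liminf_{|z|\to\infty}W(z)>0$. For $m=1$ the datum~$f$ is a pair $(u,v)$, and we recover $\gamma_p(u,v)$. Our topological assumption is the one used by Canevari and Orlandi in~\cite{CO}:
\begin{equation}\tag{H}\label{H}
 \textrm{the action of }\pi_1(\NN)\textrm{ on }\G:=\pi_{k-1}(\NN)\textrm{ is trivial.}
\end{equation}
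Then $\G$ is Abelian and its elements are the free homotopy classes of maps $\Sp^{k-1}\to\NN$. As in~\cite{CO2,CLOBO}, we define
\begin{equation}\label{norm}
 E_p(\sigma):=\inf_{\varphi\in\sigma}\int_{\Sp^{k-1}}|\nabla\varphi|^p,
 \qquad
 |\sigma|:=\inf\Big\{\sum_iE_k(\sigma_i)\colon\sum_i\sigma_i=\sigma\Big\}.
\end{equation}

Let $d:=n-k$. Each extension of~$f$ to the $(k-1)$-skeleton of $\MM\times\overline B^m$ has an obstruction class, which Poincar\'e duality identifies with an element of $H_{d+m}(\MM;\G)$. We write $\OO(f)$ for the set of all the classes obtained in this way. The width $\LL(\OO(f))$ is the least mass level at which an $m$-parameter family of $d$-cycles can sweep out one of these classes. As in~\cite{Stern-MP}, the families are discrete and arbitrarily fine in the flat topology; the definition is given in~\eqref{width}.

\begin{theorem}\label{th:main}
Let $2\leq k<n$ and $1\leq m\leq k$. Assume that $\MM$ is oriented and that $\NN$ satisfies~\eqref{H}. Then, for every smooth $f\colon\MM\times\Sp^{m-1}\to\NN$, the following limits exist in $[0,+\infty]$ and
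\[
 \lim_{p\uparrow k}\,(k-p)\,\gamma_p(f)=\lim_{\eps\to0}\frac{c_\eps(f)}{|\log\eps|}=\LL(\OO(f)).
\]
\end{theorem}

We write $\LL_\Z(\xi)$ for the width of a single integral class~$\xi$, computed with the usual mass of integral currents.

\begin{corollary}\label{cor:spheres}
Let $\MM$ be oriented.
\begin{enumerate}[label=(\roman*)]
\item Let $n>k$, let $u,v\colon\MM\to\Sp^{k-1}$ be smooth, and let $\xi$ be the Poincar\'e dual of $v^*\omega-u^*\omega$, where $\omega$ generates $H^{k-1}(\Sp^{k-1};\Z)$. Then
\[
 \lim_{p\uparrow k}\,(k-p)\,\gamma_p(u,v)=(k-1)^{k/2}\,\HH^{k-1}(\Sp^{k-1})\,\LL_\Z(\xi).
\]
\item Let $n\geq3$. The values~\eqref{cGL} satisfy $c_\eps(\MM)/|\log\eps|\to\pi\,\LL_\Z([\MM])$, where $\LL_\Z([\MM])$ is the width of the two-parameter sweepouts of~$\MM$ by $(n-2)$-cycles.
\end{enumerate}
\end{corollary}

The rate of growth can be determined with no assumption on the target.

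\begin{prop}\label{prop:rate}
Let $2\leq k\leq n$ and $1\leq m\leq k$. There is $c=c(\MM,\NN,k,m)>0$ such that, if $f$ has no continuous extension to the $k$-skeleton of $\MM\times\overline B^m$, then
\[
 \liminf_{p\uparrow k}\,(k-p)\,\gamma_p(f)\geq c,\qquad
 \liminf_{\eps\to0}\frac{c_\eps(f)}{|\log\eps|}\geq c.
\]
Neither~\eqref{H} nor orientability is assumed.
\end{prop}

For $m=1$ the hypothesis says that $u$ and~$v$ are not $(k-1)$-homotopic. Thus Stern's upper bound has the optimal order in every case.

The lower bounds rest on an idea from~\cite{CO}. There, the singular set of a map in dimension~$k$ is read off from its homotopy classes on the cells of a grid. The classes on the lateral cells of a cylinder over the grid form a chain that connects two singular sets, and whose mass is controlled by the energy. Neither differential forms nor a retraction of~$\R^{\nu'}$ onto~$\NN$ are involved. We replace the cylinder by the product of a triangulation of~$\MM$ with a subdivision of the parameter space. The homotopy classes on its $k$-cells then give a whole sweepout, together with its homology class.

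For the upper bound we do not interpolate between recovery maps. We assemble a sweepout into a single cycle in $\MM\times\R^m$ and construct one recovery map~$V$ for that cycle. The main step is Proposition~\ref{prop:slices}: a bound on the \emph{average} energy of the slices of~$V$, over small cubes of parameters, yields a continuous family with almost the same bound on \emph{every} member. Its proof adapts to energies the localisation of families of cycles by Guth and Liokumovich~\cite{GL}, in which one keeps the cheapest competitor on each small piece of~$\MM$ and then contracts radially in small balls.

\paragraph{Further questions.}
Our upper bound uses $n>k$, since for $n=k$ a radial contraction has a cost of leading order. We do not identify the limit when $n=k$, nor when~\eqref{H} fails. Moreover, Theorem~\ref{th:main} concerns values only. It does not say that the energy of the corresponding critical points concentrates on an integral varifold.

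\paragraph{Plan of the paper.}
Section~\ref{sect:chains} deals with chains and sweepouts, and Section~\ref{sect:maps} with homotopy classes and their energy. In Section~\ref{sect:singular} we estimate the singular set of a single map. Section~\ref{sect:families} contains the constructions needed for the upper bound. The results stated above are proved in Section~\ref{sect:proof}.

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\section{Flat chains and sweepouts}\label{sect:chains}

\subsection{Flat chains}

\paragraph{Notation.}
Let $\Pi$ be the nearest-point projection onto~$\MM$. We fix a smooth triangulation of~$\MM$. It identifies $\MM$, in a bi-Lipschitz way, with a polyhedron in a Euclidean space, and the word ``polyhedral'' refers to this structure. Masses are computed with the Riemannian metric.

The edgewise subdivision of order~$q$ of the simplex $\{0\leq t_1\leq\dots\leq t_j\leq q\}$ is the one cut out by the hyperplanes $t_i\in\Z$ and $t_i-t_{i'}\in\Z$. It is compatible with faces, so it applies to any complex with ordered vertices~\cite{EG}. For $h=1/q$, let $X_h$ be the edgewise subdivision of order~$q$ of our triangulation. Its simplices are uniformly bi-Lipschitz to balls of radius~$h$. The cell $\tau^*$ dual to a $j$-simplex~$\tau$ has volume at most~$Ch^{n-j}$.

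\paragraph{Known results.}
In this section, $\G$ is a normed Abelian group whose bounded subsets are finite, and $d\geq1$. A \emph{chain} is a compactly supported flat chain of finite mass with coefficients in~$\G$. We denote its mass by~$\M(S)$ and its mass measure by~$\|S\|$. We use the following facts.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} A sequence of cycles in~$\MM$ with bounded masses has a subsequence that converges in the flat norm to a cycle of finite mass~\cite{Fleming}.
\item\label{C2} Every chain is rectifiable, because $\G$ is discrete~\cite{White-Rect}.
\item\label{C3} Let $A$ be a chain in~$\MM$ with polyhedral boundary, and let $\eta>0$. Then $A=P+\partial B$ for some chains $P$, $B$ in~$\MM$, with $P$ polyhedral, $\M(P)\leq C\,\M(A)+\eta$ and $\M(B)\leq\eta$. This is the deformation theorem~\cite{White-Def}, followed by a piecewise linear neighbourhood retraction onto~$\MM$.
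\item\label{C4} Cycles modulo boundaries of chains give the singular homology $H_*(\MM;\G)$. If $d$-cycles $S_j$ converge to~$S$ in the flat norm, then for large~$j$ we have $S_j-S=\partial A_j$, with $A_j$ in~$\MM$ and $\M(A_j)\to0$. These are the usual consequences of the deformation theorem and the isoperimetric inequality~\cite{Fleming,White-Def}.
\end{enumerate}

\subsection{Sweepouts and widths}

Let $Z$ be a subdivision of an $m$-cube into congruent cubes. A \emph{$\delta$-sweepout} on~$Z$ assigns to each oriented $j$-cell $\alpha$ of~$Z$ a $(d+j)$-chain $\phi(\alpha)$ in~$\MM$, in such a way that
\[
 \partial\phi(\alpha)=\phi(\partial\alpha),\qquad
 \phi(\alpha)=0\ \textrm{ if }\alpha\subseteq\partial Z,\qquad
 \M(\phi(\alpha))<\delta\ \textrm{ if }j\geq1 .
\]
In particular, $\phi(b)$ is a $d$-cycle for each vertex~$b$. The sum of the $\phi(\alpha)$ over the $m$-cells is a cycle, whose class we denote by $[\phi]\in H_{d+m}(\MM;\G)$. This is Almgren's construction~\cite{Almgren}: a discrete family of cycles that is fine in the flat norm extends to such a~$\phi$ by isoperimetric fillings. For a set $\OO\subseteq H_{d+m}(\MM;\G)$, we define
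\begin{equation}\label{width}
 \LL(\OO):=\sup_{\delta>0}\ \inf\Big\{\max_b\M(\phi(b))\colon
 \phi\textrm{ is a $\delta$-sweepout on some }Z,\ [\phi]\in\OO\Big\}.
\end{equation}
Here $\inf\varnothing=+\infty$. Since $\LL(-\OO)=\LL(\OO)$, the sign convention for Poincar\'e duality plays no role.

\begin{lemma}\label{lemma:poly}
Given a $\delta$-sweepout~$\phi$, there is a $C\delta$-sweepout~$\phi'$, made of polyhedral chains, such that $[\phi']=[\phi]$ and $\M(\phi'(b))\leq\M(\phi(b))+\delta$ for all vertices~$b$. The constant~$C$ does not depend on $\phi$, $Z$, $\delta$.
\end{lemma}
\begin{proof}
We first push $\phi$ forward by $x\mapsto\Pi(x+y)$, for a small generic $y\in\R^\nu$. This changes the masses by a factor arbitrarily close to~$1$. By Fubini's theorem, it ensures that no measure $\|\phi(b)\|$ charges the $(n-1)$-skeleton of the fixed triangulation.

Let $S=\phi(b)$ and $\eta>0$. Up to a chain of mass less than~$\eta$, the cycle~$S$ is a finite sum of its restrictions to disjoint sets, each contained in a small convex polytope on which the metric is almost constant. By the definition of mass, each restriction is a flat limit of polyhedral chains whose masses, in the constant metric, converge to its own. The nearest-point projection keeps these chains in the polytope. Hence $S=P+A+\partial B$, with $P$ polyhedral, $\M(P)\leq\M(S)+\eta$ and $\M(A)+\M(B)\leq2\eta$. As $\partial A=-\partial P$, we may apply~\ref{C3} to~$A$. We obtain a polyhedral cycle $\phi'(b)=\phi(b)+\partial B(b)$ with $\M(\phi'(b))\leq\M(S)+C\eta$ and $\M(B(b))\leq C\eta$.

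We continue by induction on $\dim\alpha$. The chain $\phi(\alpha)+B(\partial\alpha)$ has the polyhedral boundary $\phi'(\partial\alpha)$. By~\ref{C3}, there is a chain $B(\alpha)$ of mass at most~$\eta$ such that
\[
 \phi'(\alpha):=\phi(\alpha)+B(\partial\alpha)+\partial B(\alpha)
\]
is polyhedral and has mass at most $C(\delta+\eta)$. On $\partial Z$ we take $B=0$. Summing over the $m$-cells gives $[\phi']=[\phi]$, and it remains to choose $\eta$ small.
\end{proof}

\section{Homotopy classes and their energy}\label{sect:maps}

We handle the two functionals at once, by means of a parameter $\lambda\geq2$ that tends to infinity. In the Dirichlet case, we set $p:=k-1/\lambda$ and $\eps:=\lambda^{-\lambda}$, and \emph{admissible} maps are $\NN$-valued maps of class~$W^{1,p}$. In the Ginzburg--Landau case, we set $p:=k$ and $\eps:=e^{-\lambda}$, and all $\R^{\nu'}$-valued maps of class~$W^{1,k}$ are admissible. On a domain of any dimension, we write
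\[
 e_\lambda(u):=\frac1\lambda\big(|\nabla u|^p+\eps^{-k}W(u)\big),\qquad
 \FF(u,A):=\int_Ae_\lambda(u),
\]
and $\FF(u):=\FF(u,\MM)$. The potential term vanishes in the Dirichlet case. The min-max value of~$\FF$ is denoted by~$\cc_\lambda(f)$. It equals $(k-p)\gamma_p(f)$ or $c_\eps(f)/|\log\eps|$, according to the case.

Let $\delta_*>0$ be such that the nearest-point projection $\pi_\NN$ is smooth on the closed $\delta_*$-neighbourhood of~$\NN$. The homotopy class of a continuous map with values in this neighbourhood means that of its projection.

\subsection{Obstruction classes}

We recall some facts from~\cite[Chapter~VI]{Hu}, which hold under~\eqref{H}. Let $(Y,L)$ be a CW pair and let $w\colon Y^{k-1}\cup L\to\NN$ be continuous. The classes of~$w$ on the boundaries of the $k$-cells form a cocycle $o(w)\in C^k(Y,L;\G)$. The \emph{obstruction set} of a map $g\colon L\to\NN$ consists of the classes $[o(w)]$ of all its extensions~$w$.
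\begin{enumerate}[label=(O\arabic*)]
\item\label{O1} The obstruction set depends only on the homotopy class of~$g$, and not on the cell structure. A map of pairs pulls it back into the obstruction set of the composed map.
\item\label{O2} Every cocycle whose class lies in the obstruction set equals $o(w)$ for some extension~$w$.
\end{enumerate}
The set $\OO(f)$ is the obstruction set of~$f$ in
$H^k(\MM\times\overline B^m,\MM\times\Sp^{m-1};\G)\simeq H_{d+m}(\MM;\G)$.

\subsection{Lower bounds in dimension $k$}

\begin{lemma}\label{lemma:norm}
For each $\Lambda>0$, only finitely many free homotopy classes satisfy $E_p(\sigma)\leq\Lambda$ for some $p\in[k-1/2,k]$. Moreover, $E_p(\sigma)\to E_k(\sigma)$ as $p\uparrow k$, and $E_k(\sigma)>0$ if $\sigma$ is nontrivial.
\end{lemma}
\begin{proof}
The first claim follows from the compact embedding $W^{1,k-1/2}(\Sp^{k-1})\subseteq C(\Sp^{k-1})$. For the same reason, $E_p(\sigma)$ is attained by some~$\varphi_p$, so it is positive for nontrivial~$\sigma$. H\"older's inequality gives $\limsup_{p\uparrow k}E_p(\sigma)\leq E_k(\sigma)$. Along a sequence realising the lower limit, we may assume that $\varphi_p$ converges uniformly to some $\varphi\in\sigma$. Lower semicontinuity in $W^{1,s}$ for each $s<k$, followed by the limit $s\uparrow k$, gives $\int|\nabla\varphi|^k\leq\liminf_{p\uparrow k}E_p(\sigma)$.
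\end{proof}

Consequently, there is $c_*>0$ such that $E_k(\sigma)\geq c_*$ for all nontrivial~$\sigma$. Under~\eqref{H}, formula~\eqref{norm} defines a norm on~$\G$ whose bounded sets are finite, and $|\sigma|\geq c_*$ for $\sigma\neq0$.

For an admissible map $w$ on $B_h=B^k_h$ whose trace belongs to $W^{1,p}(\partial B_h)$, we set
\[
 \EE(w):=\FF(w,B_h)+h\,\FF(w,\partial B_h).
\]
The next lemma is a form of the ball construction of Jerrard~\cite{Jerrard} and Sandier~\cite{Sandier}. The versions in~\cite{CO2,CLOBO} are stated for $(k-2)$-connected targets, so we give a proof.

\begin{lemma}\label{lemma:ball}
Let $0<h_1\leq h_2$, $\theta\in(0,1]$ and $\Lambda>0$. If $\lambda$ is large enough, $h\in[h_1,h_2]$ and $\EE(w)\leq\Lambda$, then $\dist(w,\NN)<\delta_*/2$ on~$\partial B_h$. Under~\eqref{H}, the class~$\sigma$ of~$w$ on~$\partial B_h$ satisfies
\begin{equation}\label{ball}
 |\sigma|\leq(1+\theta)\big(\FF(w,B_h)+\theta h\,\FF(w,\partial B_h)\big)\leq2\,\EE(w).
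\end{equation}
With or without~\eqref{H}, the class~$\sigma$ is trivial if $\EE(w)<c_*/2$.
\end{lemma}
\begin{proof}
Fix a small $\delta\in(0,\delta_*)$. Observe that $\eps$ tends to zero faster than any power of~$1/\lambda$, and that $\eps^{k-p}\geq1/\lambda$.

By Morrey's inequality, the trace of~$w$ is H\"older continuous with exponent $1/(2k-1)$ and constant at most~$C\lambda$. If $\dist(w,\NN)\geq\delta/2$ at a point of~$\partial B_h$, then $\dist(w,\NN)\geq\delta/4$ on a cap of radius~$\lambda^{-C}$. The potential term then exceeds~$\Lambda$ for large~$\lambda$. Hence $\dist(w,\NN)<\delta/2$ on~$\partial B_h$.

Extend $w$ to $B_{(1+\theta)h}$ by $0$-homogeneity. This adds at most $\theta h\int_{\partial B_h}|\nabla w|^p$ to $\int|\nabla w|^p$. Let $\tilde w$ be the mollification of~$w$ at scale~$\eps$, defined on $B':=B_{(1+\theta/2)h}$. For $|x|\geq h+\eps$, the H\"older bound gives $|\tilde w(x)-w(x)|<\delta/2$. Thus $\tilde w$ has class~$\sigma$ on~$\partial B'$, and the set $K:=\{\dist(\tilde w,\NN)\geq\delta\}$ lies in~$B_{h+\eps}$.

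Let $x\in K$. By Poincar\'e's inequality, either $\int_{B_\eps(x)}|\nabla w|^p\geq c\,\eps^{k-p}$, or $\dist(w,\NN)\geq\delta/2$ on half of~$B_\eps(x)$. In both cases $\FF(w,B_\eps(x))\geq c\lambda^{-2}$, with $c=c(\delta)>0$. Taking a maximal $\eps$-separated subset of~$K$, we cover $K$ by at most $\lambda^3$ open balls of radius~$\eps$.

We now alternate two operations. If two closed balls meet, we replace them by a ball that contains both and whose radius is the sum of their radii. While the closed balls are disjoint, we dilate each about its centre, at the common rate~$e^t$. At time~$t$, each radius $r_i(t)$ is at least~$\eps e^t$ and the sum of the radii is at most $\lambda^3\eps e^t$. We stop when $\eps e^t=\lambda^{-4}$, so the balls remain in~$B'$. The classes $\sigma_i(t)$ of~$\tilde w$ on their boundaries add up to~$\sigma$, and the annuli that they sweep are disjoint and avoid~$K$. Let $|\sigma|_p$ be defined as in~\eqref{norm}, with $E_p$ in place of~$E_k$. Then
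\[
 \int_{B'\setminus K}|\nabla(\pi_\NN\circ\tilde w)|^p
 \geq\int\sum_iE_p(\sigma_i(t))\,r_i(t)^{k-p}\,dt
 \geq|\sigma|_p\int_\eps^{\lambda^{-4}}r^{k-p-1}\,dr
 =(1+o(1))\,\lambda\,|\sigma|_p .
\]
The left-hand side is at most $(1+C\delta)\int_{B_{(1+\theta)h}}|\nabla w|^p$, where $C$ depends only on~$\NN$ and~$k$. In particular, $|\sigma|_p$ is bounded. By Lemma~\ref{lemma:norm}, almost optimal decompositions of~$\sigma$ only use classes from a fixed finite set, so $|\sigma|_p\geq(1-o(1))|\sigma|$. Choosing $\delta$ small gives~\eqref{ball}.

Without~\eqref{H}, if $\sigma$ is nontrivial then at each time some $\sigma_i(t)$ is nontrivial. The same computation applies with $(1-o(1))c_*$ in place of~$|\sigma|_p$.
\end{proof}

\subsection{Restriction to generic cells}

Given an admissible map $u$ on~$\MM$, we choose smooth maps $u_i\colon\MM\to\R^{\nu'}$ with $\sum_i\|u_i-u\|_{W^{1,p}}<+\infty$. We represent $u$ by $\lim_iu_i$ wherever this limit exists, and we take $u_i=u$ if $u$ is smooth. If $\zeta$ is a map with values near~$\MM$, we write $u^\zeta:=u\circ\Pi\circ\zeta$. The following averaging argument is standard; see e.g.~\cite{HangLin}.

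\begin{lemma}\label{lemma:generic}
Let $C_0\geq1$, let $h$ be small and let $x_0\in\MM$. Let $\zeta\colon\overline B^k_h\to B^\nu_{C_0h}(x_0)$ be a random $C_0$-Lipschitz map such that, for each~$z$, the law of $\zeta(z)$ has density at most~$C_0h^{-\nu}$. Then, almost surely, $u^\zeta$ is admissible, and its restriction to $\partial B_h$ is continuous, is of class~$W^{1,p}$ and coincides with its trace. Moreover,
\begin{gather}
 \Ex\,\EE(u^\zeta)\leq Ch^{-d}\,\FF(u,B_{Ch}(x_0)),\label{mean}\\
 \Ex\,\sup_{\partial B_h}|u^\zeta-v^\zeta|\leq C(h)\,\|u-v\|_{W^{1,p}(\MM)}\label{meandist}
\end{gather}
for all admissible $u$, $v$. The constant~$C$ depends only on $\MM$, $k$, $C_0$.
\end{lemma}
\begin{proof}
For every Borel function $g\geq0$ on~$\MM$ and every~$z$, we have $\Ex\,g(\Pi(\zeta(z)))\leq Ch^{-n}\int_{B_{Ch}(x_0)}g$. We integrate this inequality over $B_h$ and over~$\partial B_h$. The choice $g=\sum_i(|u_i-u|^p+|\nabla u_i-\nabla u|^p)$ shows that, almost surely, $u_i^\zeta$ converges in $W^{1,p}(B_h)$ and in $W^{1,p}(\partial B_h)$. As $p>k-1$, it also converges uniformly on~$\partial B_h$. This proves the first claim and justifies the chain rule. The choice $g=e_\lambda(u)$ gives~\eqref{mean}. The choice $g=|u-v|^p+|\nabla u-\nabla v|^p$, with Morrey's inequality, gives~\eqref{meandist}.
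\end{proof}

The $k$-cells used below are products of a simplex and a cube, both of size comparable to~$h$. We parametrise each of them by~$\overline B^k_h$, with uniform bi-Lipschitz constants, and we write $\EE(w,Q)$ for the quantity~$\EE$ computed on the cell~$Q$ in this way.

To make many generic choices at once, we will use the Lov\'asz local lemma~\cite[Chapter~5]{AlonSpencer}: \emph{if each of finitely many events has probability at most $1/(e(D+1))$, and is independent of the family formed by all but at most~$D$ of the others, then with positive probability none of them occurs.}

\section{The singular set of a single map}\label{sect:singular}

In this section and the next, the assumptions of Theorem~\ref{th:main} are in force. Let $y$ be uniformly distributed in~$B^\nu_h$, and let $u^y(x):=u(\Pi(x+y))$. Suppose that $u^y$ is continuous and $\delta_*$-close to~$\NN$ on the $(k-1)$-skeleton of~$X_h$. Following the definition of the singular set on a grid in~\cite{CO}, we set
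\[
 \Sg(u,h,y):=\sum_{T}[u^y_{|\partial T}]\,\lb T^*\rb ,
\]
where $T$ runs over the $k$-simplices of~$X_h$. This $d$-chain is dual to an obstruction cocycle, so it is a cycle. Its mass is controlled by the energy only up to a constant. The sharp constant is recovered after a small correction.

\begin{prop}\label{prop:sharp}
Given $\Lambda>0$ and $\eta>0$, there are $h\leq\eta$ and $\lambda_0$ with the following property. If $\lambda\geq\lambda_0$ and $\FF(u)\leq\Lambda$, then with probability at least $1-\eta$ the cycle $\Sg(u,h,y)$ is defined and there is a chain~$A$ in~$\MM$ such that
\[
 \M(A)\leq\eta,\qquad\M\big(\Sg(u,h,y)+\partial A\big)\leq\Lambda .
\]
\end{prop}
\begin{proof}
Suppose not. Then there are $h_j\to0$, $\lambda_j\to+\infty$ and maps~$u_j$ with $\FF(u_j)\leq\Lambda$ for which the conclusion fails. We may take $\lambda_j$ so large that Lemma~\ref{lemma:ball} applies, with $\theta=1$, to cells of size~$h_j$ on which $\EE\leq h_j^{-d-1/2}$. We may also assume that the measures $e_{\lambda_j}(u_j)\,dx$ converge weakly$^*$ to a measure~$\mu$, so that $\mu(\MM)\leq\Lambda$. We write $S_j(y):=\Sg(u_j,h_j,y)$ and omit the index from~$h_j$.

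\setcounter{step}{0}
\begin{step}[$S_j(y)$ converges in probability]
Let $y$, $y'$ be independent. On the cylinder $X_h\times[0,h]$, consider the map $\zeta(x,t):=x+(1-t/h)y+(t/h)y'$. By~\eqref{mean}, the sum of $\EE(u_j^\zeta,Q)$ over all the $k$-cells~$Q$ of the cylinder has mean at most~$C\Lambda h^{-d}$. So, with probability at least $1-C\Lambda h^{1/2}$, it does not exceed~$h^{-d-1/2}$. In that event all the homotopy classes are defined, and the cocycle condition reads
\[
 S_j(y')-S_j(y)=\pm\,\partial\sum_{\dim\tau=k-1}
 \big[u^\zeta_{j\,|\partial(\tau\times[0,h])}\big]\,\lb\tau^*\rb .
\]
By~\eqref{ball}, the chain under the boundary sign has mass at most $Ch^{d+1}h^{-d-1/2}=Ch^{1/2}$. In the same way, $\M(S_j(y'))\leq C\Lambda$ with probability at least~$1/2$.

By Fubini's theorem, we can fix $y'=y'_j$ so that this mass bound holds and the flat distance between $S_j(y)$ and $S_j(y'_j)$ tends to zero in probability. By~\ref{C1}, along a subsequence $S_j(y)$ converges in probability, in the flat norm, to a cycle~$S$ that does not depend on~$y$. We will show that $\M(S)\leq\Lambda$. In view of~\ref{C4}, this contradicts the choice of~$u_j$.
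\end{step}

\begin{step}[intersection with discs]
Let $\theta\in(0,1)$, and let $\Psi\colon\overline B^d_r\times\overline B^k_r\to\MM$ be a smooth $(1+\theta)$-bi-Lipschitz chart with image~$U$. For $z\in B^d_r$ and $\rho\in(r/2,r)$, let $D=D_{z,\rho}$ be the disc $\Psi(z,\cdot)\colon\overline B^k_\rho\to\MM$. For a rectifiable $d$-chain~$R$ and almost every $(z,\rho)$, the intersection index $R\cdot D\in\G$ is the signed sum of the multiplicities of~$R$ along~$D$. Equivalently, it is the multiplicity at~$z$ of the projection onto~$\R^d$ of the part of~$R$ that lies in $\Psi(B^d_r\times B^k_\rho)$. If $R=\partial A$, slicing $A$ by the radial variable of~$B^k_r$ gives $\iint|R\cdot D|\,dz\,d\rho\leq C\,\M(A)$. By~\ref{C4}, it follows that $S_j(y)\cdot D\to S\cdot D$ in measure with respect to $(y,z,\rho)$.

We claim that, outside a set of triples $(y,z,\rho)$ whose measure tends to zero,
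\begin{equation}\label{index}
 [u^y_{j\,|\partial D}]=\pm\,S_j(y)\cdot D .
\end{equation}
Fix $(z,\rho)$. Triangulate $\overline B^k_\rho$ by uniformly shaped simplices of size~$ch$, with $c$ so small that $D$ has a simplicial approximation $\varphi\colon\overline B^k_\rho\to X_h$. The map~$\varphi$ is $C$-Lipschitz and $|\varphi-D|\leq Ch$. On $\partial B^k_\rho\times[0,h]$, set $H(\cdot,t):=(1-t/h)D+(t/h)\varphi$.

Add up the quantities $\EE(u_j^{H+y},Q)$, over the $k$-cells~$Q$ of this cylinder, and the quantities $\EE(u_j^y,T)$, over the $k$-simplices~$T$ of~$X_h$ whose dual cell meets the image of~$\Pi\circ H$. By~\eqref{mean}, the mean of this sum is at most
\[
 Ch^{-d}\,\FF\big(u_j,\{\dist(\cdot,\partial D)<Ch\}\big).
\]
A given point of~$\MM$ is within distance $Ch$ of~$\partial D$ only for a set of pairs $(z,\rho)$ of measure at most~$Ch^{d+1}$. Hence the integral of the last expression over $(z,\rho)$ is at most~$C\Lambda h$.

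By Markov's inequality, it suffices to prove~\eqref{index} when $S_j(y)$ is defined and the sum is smaller than~$c_*/2$. By Lemma~\ref{lemma:ball}, all the cells in the sum then carry the trivial class. It follows that $u_j^y\circ D$ and $u_j^y\circ\varphi$ are homotopic on~$\partial B^k_\rho$, and that $\Pi\circ H$ avoids $\spt S_j(y)$. The class of $u^y_j\circ\varphi$ on~$\partial B^k_\rho$ is the value of the obstruction cocycle on the simplicial chain~$\varphi$, that is, $\pm S_j(y)\cdot\varphi$. By homotopy invariance of the intersection index, this equals $\pm S_j(y)\cdot D$. The claim follows.
\end{step}

\begin{step}[the mass of~$S$]
By Step~2, the class of~$u_j^y$ on~$\partial D$ has norm $|S\cdot D|$, outside a set of triples of vanishing measure. Given $\Lambda'>0$, we have $\EE(u_j^y\circ D)\leq\Lambda'$ outside a set of measure at most~$C/\Lambda'$. We apply~\eqref{ball} to the remaining triples and integrate. We then let $j\to+\infty$ and $\Lambda'\to+\infty$. Since $|S\cdot D|$ is integrable, and $\Pi(\cdot+y)$ tends to the identity in~$C^1(\MM)$, we obtain
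\begin{equation}\label{domination}
 \frac2r\int_{r/2}^r\int_{B^d_r}|S\cdot D_{z,\rho}|\,dz\,d\rho\leq(1+C\theta)\,\mu(U).
\end{equation}
Here the boundary term in~\eqref{ball}, once averaged over~$\rho$, has been absorbed into $C\theta\mu(U)$.

By~\ref{C2}, $S$ is carried by a rectifiable set~$\Gamma$, with a multiplicity $\sigma(x)$ in the countable group~$\G$. Near $\HH^d$-almost every $x\in\Gamma$, the cycle~$S$ is a $C^1$ submanifold with constant multiplicity~$\sigma(x)$, up to a chain of mass $o(r^d)$ in~$B_r(x)$. Take for~$\Psi$ normal coordinates at~$x$ in which $\R^d\times\{0\}$ is the tangent plane. As $r\to0$, the left-hand side of~\eqref{domination} is $(1+o(1))\,|\sigma(x)|\,|B^d_r|$. For almost every $x\in\Gamma$, the ratio $\mu(U)/|B^d_r|$ tends to the density of~$\mu$ with respect to the restriction of $\HH^d$ to~$\Gamma$. As $\theta$ is arbitrary, we conclude that $\|S\|\leq\mu$. Hence $\M(S)\leq\Lambda$.\qedhere
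\end{step}
\end{proof}

\section{Construction of families with controlled energy}\label{sect:families}

Let $f_\infty(x,a):=f(x,a/|a|)$ for $x\in\MM$ and $a\in\R^m\setminus\{0\}$. The upper bound in Theorem~\ref{th:main} comes from the following two statements.

\begin{prop}\label{prop:recovery}
Let $\Sigma$ be a polyhedral $(d+m)$-cycle in $\MM\times\R^m$ whose homology class belongs to~$\OO(f)$. Let $A_1,\dots,A_N$ be compact sets and let $\eta>0$. There are locally admissible maps $V_\lambda$ on $\MM\times\R^m$, equal to~$f_\infty$ outside a compact set that depends only on $\Sigma$ and~$f$, such that
\[
 \limsup_{\lambda\to+\infty}\FF(V_\lambda,A_i)\leq\|\Sigma\|(A_i)+\eta\qquad\textrm{for all }i.
\]
\end{prop}

\begin{prop}\label{prop:slices}
For each $\eta\in(0,1)$ there is $\ell\in(0,1)$, depending only on $\MM$, $k$, $m$, $\eta$, with the following property. Let $\lambda\geq2$ and $\Lambda>0$. Let $V$ be a locally admissible map on $\MM\times\R^m$, equal to~$f_\infty$ outside a compact set, such that
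\begin{equation}\label{average}
 \FF(V,\MM\times Q)\leq\Lambda\,\ell^m\qquad\textrm{for every cube }Q=b+[0,\ell]^m,\ b\in\ell\Z^m .
\end{equation}
Then $\cc_\lambda(f)\leq(1+C\eta)\Lambda+C_f/\lambda$. The constant~$C$ depends only on $\MM$, $k$, $m$, and $C_f$ depends on~$f$ as well.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:recovery}}

Recovery maps for a prescribed polyhedral singular set are constructed in~\cite{ABO,CO2,CLOBO} when the target is $(k-2)$-connected. Here we obtain a first map from obstruction theory, and then improve its profile. Let $q:=d+m$.

\begin{proof}[Proof of Proposition~\ref{prop:recovery}]
\setcounter{step}{0}
\begin{step}[a map with singular set~$\Sigma$]
Triangulate $\MM\times\R^m$ so that $\Sigma$ is simplicial and each simplex lies over a simplex of~$\MM$. Let $Y$ be the dual cell complex. Choose $R\geq1$ with $\spt\Sigma\subseteq\MM\times B^m_R$, and let $L$ be the union of the closed cells of~$Y$ that do not meet $\MM\times\overline B^m_R$. By~\ref{O1}, the cocycle dual to~$\Sigma$ represents an element of the obstruction set of the restriction of $f_\infty$ to~$L$. By~\ref{O2}, it equals $o(V)$ for an extension $V\colon Y^{k-1}\cup L\to\NN$, which we may take to be Lipschitz.

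We extend $V$ radially, from the barycentres, to the finitely many remaining cells, in order of increasing dimension. The resulting map is locally Lipschitz outside a finite union~$P$ of simplices of dimension at most~$q$. Near~$P$ it satisfies
\begin{equation}\label{nice}
 |\nabla V|\leq C_0/\dist(\cdot,P).
\end{equation}
Its class around a $q$-simplex of~$P$ is, up to sign, the multiplicity of~$\Sigma$ on that simplex. This multiplicity may be zero.
\end{step}

\begin{step}[the energy of such maps]
Consider any $\NN$-valued map~$V$ that is locally Lipschitz outside a compact set~$P$ and satisfies a bound of the form~\eqref{nice}, where $P$ lies in a finite union of Lipschitz images of~$[0,1]^q$. Set $V_\lambda:=V$ in the Dirichlet case, and $V_\lambda:=\min\{1,\dist(\cdot,P)/\eps\}\,V$ in the Ginzburg--Landau case.

For a compact set $P'\subseteq P$, the $t$-neighbourhood of~$P'$ has volume at most $(C\HH^q(P')+o(1))\,t^k$ as $t\to0$; see~\cite[3.2.39]{Federer}. In particular, in the Ginzburg--Landau case the $\eps$-neighbourhood of~$P$ contributes $O(1/\lambda)$ to~$\FF$. Integrating over the level sets of $\dist(\cdot,P)$, we see that the measures $e_\lambda(V_\lambda)$ are locally bounded, and that each of their weak$^*$ limits~$\mu$ is carried by~$P$ and has bounded density with respect to~$\HH^q$.

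At a point near which $P$ is a smooth $q$-dimensional submanifold, polar coordinates give two bounds on this density. It is at most $CC_1^k$ if $|\nabla V|\leq C_1/\dist(\cdot,P)+O(1)$ near the point. It is at most $(1+C\theta)\int_{\Sp^{k-1}}|\nabla\varphi|^k$ if $V=\varphi(x''/|x''|)$ in $(1+\theta)$-bi-Lipschitz coordinates $(x',x'')\in\R^q\times\R^k$.
\end{step}

\begin{step}[inserting almost optimal profiles]
Let $V$, $P$ be as in Step~1, and let $\theta>0$ be small. By Vitali's theorem, we can cover~$P$, up to a set of $\HH^q$-measure at most~$\theta$, by finitely many disjoint closed discs. We take each disc of diameter less than~$\theta$, inside an open $q$-simplex, and of the form $\overline B^q_r\times\{0\}$ in smooth $(1+\theta)$-bi-Lipschitz coordinates in which $P=\{x''=0\}$. We modify $V$ in the lens $\{|x''|<s(x')\}$ around each disc, where $s(x'):=\kappa(r-|x'|)$. The number $\kappa\in(0,\theta)$ is so small that the lenses are pairwise disjoint.

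Let $\varphi(x',\omega):=V(x',s(x')\omega)$ for $|x'|<r$ and $\omega\in\Sp^{k-1}$. By~\eqref{nice}, we have $|\nabla_\omega\varphi|\leq CC_0$ and $|\nabla_{x'}\varphi|\leq CC_0/s(x')$. Set $r':=(1-\theta)r$. Choose a smooth function~$\chi$ with values in~$[0,1]$, compactly supported in the lens and equal to~$1$ near $\overline B^q_{r'}\times\{0\}$. In the lens, we replace $V$ by
\[
 \varphi\big((1-\chi(x))\,x',\ x''/|x''|\big).
\]
The values on the boundary of the lens are unchanged. Near each point of $B^q_r\times\{0\}$, the gradient is at most $CC_0/|x''|+O(1)$. The new map equals $\varphi(0,x''/|x''|)$ on a thinner lens $\{|x''|\leq s'(x')\}$, where $s'(x'):=\kappa'(r'-|x'|)$ and $0<\kappa'<\kappa$.

Let $\sigma$ be the class of~$\varphi(0,\cdot)$. Choose smooth maps $\varphi_i\colon\Sp^{k-1}\to\NN$ whose classes add up to~$\sigma$ and such that $\sum_i\int|\nabla\varphi_i|^k\leq|\sigma|+\theta$. There are distinct points $z_i\in B^k$ and a locally Lipschitz map $\psi\colon\overline B^k\setminus\{z_i\}_i\to\NN$, equal to $\varphi(0,\cdot)$ on~$\Sp^{k-1}$ and to $\varphi_i((z-z_i)/|z-z_i|)$ near~$z_i$. In the thinner lens, we replace the map by $\psi(x''/s'(x'))$.

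The final map satisfies the assumptions of Step~2. Its singular set is obtained from~$P$ by replacing each disc $B^q_{r'}\times\{0\}$ with the graphs $x''=s'(x')z_i$. Near almost every point of the $i$-th graph, the map is $\varphi_i(\tilde x''/|\tilde x''|)$ in the $(1+C\theta)$-bi-Lipschitz coordinates $(x',\tilde x''):=(x',x''-s'(x')z_i)$. So the graphs over one disc have $\mu$-measure at most $(1+C\theta)(|\sigma|+\theta)\,|B^q_r|$. The rest of the singular set has $\HH^q$-measure at most $C\theta(1+\HH^q(P))$, and the density of~$\mu$ on it is at most~$CC_0^k$. Therefore
\[
 \mu(A_i)\leq\|\Sigma\|\big(\{\dist(\cdot,A_i)\leq2\theta\}\big)+C'\theta,
\]
where $C'$ does not depend on~$\theta$ or on the limit~$\mu$. We conclude by choosing $\theta$ small.\qedhere
\end{step}
\end{proof}

\subsection{Proof of Proposition~\ref{prop:slices}}

We first produce a finite collection of maps $x\mapsto V(x,\psi(x))$, indexed by the vertices of a triangulation of the parameter space. Maps at the vertices of one simplex will differ only in at most $m$ small balls. We then fill in the simplices by radial contractions, a device that goes back to~\cite{BrezisLi,HangLin} in the setting of Sobolev maps.

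\begin{proof}[Proof of Proposition~\ref{prop:slices}]
Constants denoted by~$C$ depend only on $\MM$, $k$, $m$. We use three small numbers. We set $\kappa:=\eta^2$. The radius $r=r(\eta)$ will be fixed in Steps~4 and~5, independently of~$\ell$. Finally, we take $\ell:=\eta\kappa r$.

Fix Borel representatives of $V$ and~$\nabla V$, and write $e:=e_\lambda(V)$. Let $Z$ be a cube centred at the origin and subdivided by the grid~$\ell\Z^m$. We take it so large that $|a|\geq1$ and $V(\cdot,a)=f_\infty(\cdot,a)$ whenever $\dist(a,\partial Z)\leq3m$. Let $x_1,\dots,x_L$ be a maximal $r$-separated subset of~$\MM$. The balls $B_r(x_l)$ cover~$\MM$, and each point lies in at most~$C$ of the balls $B_{3r}(x_l)$.

\setcounter{step}{0}
\begin{step}[choice of the slices and of the transition layers]
For each vertex $b$ of~$Z$, choose $a_b$ uniformly at random in the set of points $a\in b+[0,\ell]^m$ such that
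\begin{equation}\label{goodslice}
 \int_\MM e(x,a)\,dx\leq(1+\eta)\Lambda .
\end{equation}
By~\eqref{average}, this set has measure at least~$\eta\ell^m/2$. For each cell $\beta$ of~$Z$, choose $\rho_\beta$ uniformly in~$[r,2r]$. All these choices are independent. Let $\chi_{l,\beta}$ be the function on~$\MM$ that equals~$1$ where $\dist(\cdot,x_l)\leq\rho_\beta$, vanishes where $\dist(\cdot,x_l)\geq\rho_\beta+\kappa r$, and is affine in the distance in between.

Let $\alpha$ be an $m$-cell. Given faces $\beta_1,\dots,\beta_L$ of~$\alpha$ (possibly equal to~$\alpha$) and vertices $b_1,\dots,b_L$ of~$\alpha$, we set
\begin{equation}\label{hybrid}
 \omega_l:=\chi_{l,\beta_l}\prod_{l'<l}(1-\chi_{l',\beta_{l'}}),\qquad
 \psi:=\sum_{l=1}^L\omega_l\,a_{b_l}.
\end{equation}
The functions $\omega_l$ form a partition of unity. Hence $\psi$ takes values in the cube $\alpha^+:=\alpha+[0,\ell]^m$, and $|\nabla\psi|\leq C\ell/(\kappa r)=C\eta$. Let $\Gamma_\alpha$ be the set of points where $0<\chi_{l,\beta}<1$ for some~$l$ and some face $\beta$ of~$\alpha$. Outside~$\Gamma_\alpha$, each $\omega_l$ equals $0$ or~$1$.

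Fix $x\in\MM$. The probability that $x\in\Gamma_\alpha$ is at most~$C\kappa$. The value $\psi(x)$ depends only on the pairs $(\beta_l,b_l)$ with $x\in B_{3r}(x_l)$, and there are at most~$C$ ways of choosing these pairs. Fix one of these choices and condition on the radii. Then $\psi(x)$ is a fixed convex combination of the independent points~$a_b$, and one of the weights is at least~$2^{-m}$. So its law has density at most~$C/(\eta\ell^m)$. Using~\eqref{average}, we obtain
\[
 \Ex\int_{\Gamma_\alpha}\max_\psi e(x,\psi(x))\,dx
 \leq\frac{C\kappa}{\eta\,\ell^m}\,\FF(V,\MM\times\alpha^+)\leq C\eta\Lambda,
\]
where the maximum is taken over all the maps~\eqref{hybrid} associated with~$\alpha$.

The random variable on the left is independent of those attached to the cubes that do not meet~$\alpha$. By Markov's inequality and the local lemma, with positive probability we have
\begin{equation}\label{layers}
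 \int_{\Gamma_\alpha}\max_\psi e(x,\psi(x))\,dx\leq C\eta\Lambda\qquad\textrm{for all }\alpha .
\end{equation}
The density bound also shows, as in Lemma~\ref{lemma:generic}, that almost surely each of the finitely many maps $V(\cdot,\psi(\cdot))$ is admissible and obeys the chain rule. We fix a choice of the $a_b$ and~$\rho_\beta$ with all these properties.
\end{step}

\begin{step}[the cheapest slice on each piece]
A \emph{word} is a sequence of cells $\beta_1\subseteq\beta_2\subseteq\dots\subseteq\beta_L$ of~$Z$. Given a word, define $\omega_l$ by~\eqref{hybrid} and let $U_l:=\{\omega_l=1\}$. Let $b_l$ be the vertex $b$ of~$\beta_l$ that minimises $\int_{U_l}e(x,a_b)\,dx$, ties being broken by a fixed ordering of the vertices. This determines a map~$\psi$. We associate with the word the maps
\[
 \Theta(x):=(x,\psi(x)),\qquad v:=V\circ\Theta .
\]
Let $\alpha$ be an $m$-cell containing~$\beta_L$. The sets $U_l$ are disjoint and cover $\MM\setminus\Gamma_\alpha$. A vertex $b$ of~$\beta_1$ belongs to every~$\beta_l$, so by~\eqref{goodslice}
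\[
 \sum_l\int_{U_l}e(x,a_{b_l})\,dx\leq\sum_l\int_{U_l}e(x,a_b)\,dx\leq(1+\eta)\Lambda .
\]
Combining this with~\eqref{layers} and the bound on~$\nabla\psi$, we find
\begin{equation}\label{vertexenergy}
 \FF(v)\leq(1+C\eta)\Lambda .
\end{equation}

The construction is local. Suppose that two words differ only at positions in a set~$J$. If $B_{3r}(x_l)$ meets none of the balls $B_{3r}(x_{l'})$ with $l'\in J$, then $\omega_l$ and $b_l$ are the same for both words. Hence the two maps~$\Theta$ agree outside $\bigcup_{l\in J}B_{9r}(x_l)$.
\end{step}

\begin{step}[words as vertices of a triangulation]
A simplex of the barycentric subdivision of~$Z$ corresponds to a flag $\alpha_0\subsetneq\dots\subsetneq\alpha_j$. Writing $\hat\alpha_i$ for the barycentres, its points are
\[
 \sum_{i=0}^j\frac{t_{i+1}-t_i}{L}\,\hat\alpha_i,\qquad 0=t_0\leq t_1\leq\dots\leq t_j\leq t_{j+1}=L .
\]
Let $Z'$ be the edgewise subdivision of order~$L$ of this complex. Its vertices are the points with integer~$t_i$. With such a vertex we associate the word given by $\beta_l:=\alpha_i$ for $t_i<l\leq t_{i+1}$. This word does not depend on the flag used to represent the vertex. By Step~2, we have thus defined $\Theta_a$ and~$v_a$ for each vertex $a$ of~$Z'$.

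For a simplex $\Delta$ of~$Z'$, let $J(\Delta)$ be the set of positions at which the words of its vertices are not all equal. On the vertices of~$\Delta$, each $t_i$ takes at most two values, and these are consecutive. Therefore $J(\Delta)$ has at most $m$ elements. Also, $J(\Delta')\subseteq J(\Delta)$ if $\Delta'$ is a face of~$\Delta$.
\end{step}

\begin{step}[filling in the simplices]
Let $K:=e^{1/\eta}$ and $r_j:=9r(3K)^{mj}$. We take $r$ so small that normal coordinates on balls of radius~$r_m$ are $(1+\eta)$-bi-Lipschitz. By induction on~$j$, we define $\Theta_a$ and $v_a=V\circ\Theta_a$ for $a$ in each $j$-simplex~$\Delta$, in such a way that:
\begin{enumerate}[label=(\alph*)]
\item $a\mapsto v_a$ is continuous in~$W^{1,p}$, and $\FF(v_a)\leq(1+C\eta)\Lambda$;
\item outside $\bigcup_{l\in J(\Delta)}B_{r_j}(x_l)$, the map $\Theta_a$ does not depend on $a\in\Delta$.
\end{enumerate}
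For $j=0$ this is~\eqref{vertexenergy}. Let $j\geq1$, and let $\Theta^0$, $v^0$ be the maps at one vertex of~$\Delta$. By Step~2 and the induction hypothesis, for all $a'\in\partial\Delta$ we have $\Theta_{a'}=\Theta^0$ outside the balls $B_s(x_l)$, $l\in J(\Delta)$, where $s:=r_{j-1}$.

As long as two of the centres are at distance at most~$2Ks$, we discard one of them and replace $s$ by~$3Ks$. This happens fewer than $m$ times. At the end, the balls of radius~$s$ cover the original ones, the concentric balls of radius $Ks$ are disjoint, and $Ks\leq r_j$. Since $\int_s^{Ks}d\rho/\rho=1/\eta$, around each remaining centre there is a radius $\rho\in(s,Ks)$ such that $v^0$ restricts to its trace on~$\partial B_\rho$, this trace is of class~$W^{1,p}$, and
\begin{equation}\label{radius}
 \rho\int_{\partial B_\rho}e_\lambda(v^0)\leq\eta\,\FF(v^0,B_{Ks}).
\end{equation}

Write $a\in\Delta$ as $\hat\Delta+t(a'-\hat\Delta)$, where $\hat\Delta$ is the barycentre, $a'\in\partial\Delta$ and $t\in[0,1]$. In normal coordinates on each ball~$B_\rho$, we set
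\[
 \Theta_a(x):=\Theta_{a'}\Big(\frac{x}{\max\{t,\,|x|/\rho\}}\Big),
\]
and we set $\Theta_a:=\Theta^0$ elsewhere. For $t=1$ this is~$\Theta_{a'}$, and for $t=0$ it does not depend on~$a'$. By scaling,
\[
 \FF(v_a,B_\rho)\leq(1+C\eta)\Big(t^{\,n-p}\,\FF(v_{a'},B_\rho)
 +\frac{\rho}{n-p}\int_{\partial B_\rho}e_\lambda(v^0)\Big).
\]
The potential term scales with $n$ in place of $n-p$, so it is covered by this estimate. We have $n-p\geq1$, because $n>k$. Summing over the balls and using~\eqref{radius}, we obtain the energy bound in~(a), with a larger constant. Continuity for $t>0$ follows from the continuity of dilations in~$W^{1,p}$. It also holds at $t=0$, since the $W^{1,p}$-norm of~$v_a$ on~$B_{t\rho}$ tends to zero uniformly in~$a'$. Property~(b) holds by construction. The induction ends after $m$ steps.
\end{step}

\begin{step}[the boundary condition]
The maps $\Theta$ at the vertices are $C$-Lipschitz. The argument of Step~4, applied to~$\Theta_a$ itself, shows that $a\mapsto\Theta_a$ is continuous in~$W^{1,k}$ and that $\int_\MM|\nabla\Theta_a|^k\leq C$. The first component of $\Theta_a(x)$ is within distance $Cr_m$ of~$x$, and the second is within distance $2m\ell$ of~$a$. If $r$ is small enough, then for $a\in\partial Z$ and $t\in[0,1]$ we can define
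\[
 v_{a,t}:=f_\infty\circ(\Pi\times\mathrm{id})\circ\big((1-t)\,\Theta_a+t\,(\mathrm{id}_\MM,a)\big).
\]
These maps take values in~$\NN$, depend continuously on $(a,t)$ in~$W^{1,k}$, and satisfy $\FF(v_{a,t})\leq C_f/\lambda$. Moreover, $v_{a,0}=v_a$ and $v_{a,1}=f(\cdot,a/|a|)$. We attach this homotopy to~$Z$ as a collar and identify the result radially with~$\overline B^m$. This gives a competitor for~$\cc_\lambda(f)$ with the required energy bound.\qedhere
\end{step}
\end{proof}

\section{Proof of Theorem~\ref{th:main}, Corollary~\ref{cor:spheres} and Proposition~\ref{prop:rate}}\label{sect:proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\LL:=\LL(\OO(f))$. We must show that $\cc_\lambda(f)\to\LL$ as $\lambda\to+\infty$.

\setcounter{step}{0}
\begin{step}[upper bound]
We may assume that $\LL<+\infty$. Let $\eta\in(0,1)$, let $\ell$ be given by Proposition~\ref{prop:slices}, and let $\delta:=\eta\ell^m$. By~\eqref{width} and Lemma~\ref{lemma:poly}, there is a polyhedral $C\delta$-sweepout~$\phi$ with $[\phi]\in\OO(f)$ and $\M(\phi(b))\leq\LL+2\eta$ for all~$b$. We place its parameter complex in~$\R^m$ as a union of cubes of the grid~$\ell\Z^m$. Writing $\alpha^*$ for the cell of the dual grid that corresponds to~$\alpha$, we set
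\[
 \Sigma:=\sum_\alpha\pm\,\phi(\alpha)\times\lb\alpha^*\rb .
\]
For the appropriate signs, the identity $\partial\phi(\alpha)=\phi(\partial\alpha)$ says that $\Sigma$ is a cycle. The projection of~$\Sigma$ onto~$\MM$ is the sum of the $\phi(\alpha)$ over the $m$-cells, so its class is~$[\phi]$.

Let $Q$ be a closed cube of the grid. The terms with $\dim\alpha=0$ contribute at most $(\LL+2\eta)\ell^m$ to $\|\Sigma\|(\MM\times Q)$. The other terms contribute at most $C\delta=C\eta\ell^m$. We apply Proposition~\ref{prop:recovery}, with error~$\eta\ell^m$, to the finitely many sets $\MM\times Q$ on which $V_\lambda$ may differ from~$f_\infty$. On the others, $\FF(V_\lambda,\MM\times Q)\leq C_f\ell^m/\lambda$. Thus, for all large~$\lambda$, condition~\eqref{average} holds with $\Lambda=\LL+C\eta$. Proposition~\ref{prop:slices} gives
\[
 \limsup_{\lambda\to+\infty}\cc_\lambda(f)\leq(1+C\eta)(\LL+C\eta),
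\]
and we let $\eta\to0$.
\end{step}

\begin{step}[restricting a family to a product complex]
Suppose that $\liminf_{\lambda\to+\infty}\cc_\lambda(f)<\Lambda<+\infty$. Let $\eta>0$ be small and let $h\leq\eta$ be given by Proposition~\ref{prop:sharp}. There are arbitrarily large values of~$\lambda$ for which some competitor~$F$ satisfies $\FF(F_a)\leq\Lambda$ for all~$a$. We fix one such value, large enough for Proposition~\ref{prop:sharp} and for the use of Lemma~\ref{lemma:ball} below.

Identify $\overline B^m$ with a cube and let $Z$ be a fine subdivision of it, rescaled so that its edges have length~$h$. Let $t_b\colon Z\to[0,1]$ be the function that is multilinear on each cell, equals~$1$ at the vertex~$b$ and vanishes at the other vertices. Choose independent vectors $y_b$, uniformly distributed in~$B^\nu_h$, and set
\[
 \zeta(x,a):=x+\sum_bt_b(a)\,y_b\qquad\textrm{for }(x,a)\in X_h\times Z .
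\]
At each point, one of the weights $t_b(a)$ is at least~$2^{-m}$. So Lemma~\ref{lemma:generic} applies to every $k$-cell $\tau\times\alpha$ of the product complex. For each cell $\alpha$ of~$Z$, consider the following conditions, in which $\tau$ runs over the simplices of~$X_h$ of dimension $k-\dim\alpha$:
\begin{enumerate}[label=(\alph*)]
\item $\sum_\tau\EE(F_b^\zeta,\tau\times\alpha)\leq C_1\Lambda h^{-d}$ for each vertex $b$ of~$\alpha$;
\item $|F_b^\zeta-F_{b'}^\zeta|<\delta_*/2$ on $\partial(\tau\times\alpha)$, for all~$\tau$ and all vertices $b$, $b'$ of~$\alpha$;
\item if $\alpha$ is a vertex~$b$, then the conclusion of Proposition~\ref{prop:sharp} holds for $\Sg(F_b,h,y_b)$.
\end{enumerate}
By~\eqref{mean}, condition~(a) fails with probability at most~$C/C_1$. By~\eqref{meandist} and the uniform continuity of~$F$, condition~(b) fails with arbitrarily small probability if $Z$ is fine enough. Condition~(c) fails with probability at most~$\eta$. The conditions for~$\alpha$ involve only the vectors $y_b$ with $b\in\alpha$, and the number of cells that meet~$\alpha$ is bounded in terms of~$m$. By the local lemma, we can satisfy all of them at once, with $C_1$ depending only on $\MM$, $k$, $m$.

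By~(a), (b) and Lemma~\ref{lemma:ball}, the formula
\[
 w(x,a):=\pi_\NN\Big(\sum_bt_b(a)\,F_b^\zeta(x,a)\Big)
\]
defines a continuous map on the $(k-1)$-skeleton of $X_h\times Z$. On $\partial(\tau\times\alpha)$, it is homotopic to~$F^\zeta_b$ for any vertex $b$ of~$\alpha$. If $Z$ is fine enough, the same formula defines $w$ on the whole of $\MM\times\partial Z$, where it is homotopic to~$f$.
\end{step}

\begin{step}[lower bound]
By~\ref{O1}, the class of the obstruction cocycle $o:=o(w)$ belongs to~$\OO(f)$. For each $j$-cell $\alpha$ of~$Z$, we define
\[
 \phi(\alpha):=\pm\sum_{\dim\tau=k-j}o(\tau\times\alpha)\,\lb\tau^*\rb .
\]
With signs that depend only on~$j$, the cocycle condition becomes $\partial\phi(\alpha)=\phi(\partial\alpha)$. Moreover, $\phi$ vanishes on~$\partial Z$ and, up to a global sign, $[\phi]$ is the Poincar\'e dual of~$[o]$. By~(a) and~\eqref{ball},
\[
 \M(\phi(\alpha))\leq Ch^{d+j}\,\Lambda h^{-d}=C\Lambda h^j .
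\]

At a vertex, $\phi(b)=\pm\Sg(F_b,h,y_b)$. By~(c), there are chains $A_b$ with $\M(A_b)\leq\eta$ and $\M(\phi(b)+\partial A_b)\leq\Lambda$. We take $A_b=0$ for $b\in\partial Z$. We replace $\phi(b)$ by $\phi(b)+\partial A_b$ at each vertex, and $\phi([b,b'])$ by $\phi([b,b'])+A_{b'}-A_b$ on each edge. This preserves the boundary relations and the class~$[\phi]$. The result is a $C(1+\Lambda)\eta$-sweepout, with class in~$\pm\OO(f)$, whose cycles all have mass at most~$\Lambda$. As $\eta$ is arbitrary, we obtain $\LL\leq\Lambda$. Hence $\LL\leq\liminf_{\lambda\to+\infty}\cc_\lambda(f)$.\qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spheres}]
For a map $\varphi\colon\Sp^{k-1}\to\Sp^{k-1}$, the inequality of arithmetic and geometric means and H\"older's inequality give
\[
 \int_{\Sp^{k-1}}|\nabla\varphi|^k\geq(k-1)^{k/2}\,\HH^{k-1}(\Sp^{k-1})\,|\deg\varphi|^{k/(k-1)},
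\]
with equality for isometries. So the norm~\eqref{norm} on $\pi_{k-1}(\Sp^{k-1})=\Z$ is $(k-1)^{k/2}\HH^{k-1}(\Sp^{k-1})$ times the absolute value.

Since $\Sp^{k-1}$ is $(k-2)$-connected, $\OO(f)$ consists of the primary obstruction only. This is the image of $f^*\omega$ under the coboundary map of the pair $(\MM\times\overline B^m,\MM\times\Sp^{m-1})$. For $m=1$, its dual is~$\pm\xi$, which proves~(i). For $m=k=2$ and $f(x,a)=a$, its dual is~$\pm[\MM]$. Taking $W(z)=(1-|z|^2)^2/2$, we have $c_\eps(\MM)=c_\eps(f)/2$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rate}]
Fix a small value of~$h$, depending only on~$\MM$, $k$, $m$. Suppose that $\liminf_{\lambda\to+\infty}\cc_\lambda(f)<\Lambda$. We repeat Step~2 of the proof of Theorem~\ref{th:main}, leaving out condition~(c). That argument uses neither~\eqref{H}, nor the orientation, nor the inequality $n>k$. It gives a continuous map~$w$ on the union of $\MM\times\partial Z$ and the $(k-1)$-skeleton of $X_h\times Z$, homotopic to~$f$ on $\MM\times\partial Z$.

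If $C_1\Lambda h^{-d}<c_*/2$, then by~(a) and Lemma~\ref{lemma:ball} the map~$w$ is null-homotopic on the boundary of every $k$-cell. So $w$ extends to the $k$-skeleton. By the homotopy extension property, so does~$f$, contrary to the assumption. The proposition follows, with $c:=c_*h^d/(2C_1)$.
\end{proof}

\end{document}
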